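\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title[Limit $F$-signatures via Baxter operators]{Limit $F$-signatures of quartic del Pezzo surfaces and blow-ups of projective spaces via Baxter operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the blow-up of $\PP^d$ at any $d+3$ points in linearly general position, in odd characteristic $p$. We show that Frobenius splits along every divisor in $|-mK_X|$ for $m\le (p-3)/2$. As an application, the anticanonical ring of every such complex variety has a limit $F$-signature, equal to $A_d/(d+1)!$, where $A_d$ is the $d$-th zigzag number. In particular the limit is $1/6$ for every smooth quartic del Pezzo surface. We also compute the $F$-signature of a very general del Pezzo surface of degree at most four.
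\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

In the last ten years much work has been devoted to the behavior of the $F$-signature when a complex klt singularity is reduced modulo larger and larger primes; see for example \cite{CSTZ,CST,LP,Pande}. The $F$-signatures are expected to converge, and the limit is called the \emph{limit $F$-signature}. Its existence is known for toric and quotient singularities, where the value does not depend on the prime \cite{VK,WY}, and for diagonal hypersurfaces \cite{CSTZ}. The problem is already open for the anticanonical cones over del Pezzo surfaces. The first surfaces with moduli are those of degree four, and their $F$-signature does vary with the moduli (Remark \ref{rem-special}).

In this paper we solve the problem for all of these surfaces, and for their analogues in every dimension. Our main result holds in each odd characteristic and needs no genericity beyond linear general position.

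\begin{theorem}\label{thm1}
Let $k$ be an algebraically closed field of odd characteristic $p$ and let $d\ge2$. Let $X$ be the blow-up of $\PP^d_k$ at $d+3$ points, no $d+1$ of which lie on a hyperplane. If $0\le m\le\frac{p-3}2$, then for every nonzero $s\in H^0(X,-mK_X)$ the map
\[
\cO_X\longrightarrow F_*\cO_X(-mK_X),\qquad 1\mapsto s,
\]
is a split injection.
\end{theorem}

The conclusion can fail for $m=\frac{p-1}2$ (Remark \ref{rem-special}).

Define the zigzag numbers by $\sec x+\tan x=\sum A_dx^d/d!$. We write $s(R)$ for the $F$-signature and $\alpha_F$ for Pande's Frobenius $\alpha$-invariant (see \S\ref{sec2.1}). Theorem \ref{thm1} has the following application.

\begin{theorem}\label{thm2}
Let $X$ be the blow-up of $\PP^d_\CC$, $d\ge2$, at $d+3$ points in linearly general position, and let $R=\bigoplus_{m\ge0}H^0(X,-mK_X)$. There are models of $X$ and $R$ over a finitely generated subring $\Lambda\subset\CC$, and a constant $C$, with the following property. For every geometric point $t$ of $\mathrm{Spec}\,\Lambda$ of characteristic $p>0$,
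\[
\frac{A_d}{(d+1)!}-\frac Cp\le s(R_t)\le\frac{A_d}{(d+1)!},\qquad
\frac12-\frac Cp\le\alpha_F(X_t)\le\frac12 .
\]
In particular the limit $F$-signature of $R$ exists and equals $A_d/(d+1)!$.
\end{theorem}

For $d=2,3,4,5$ the limits are $\frac16,\frac1{12},\frac1{24},\frac1{45}$. The Fano variety $\mathrm{Proj}\,R$ depends on $d$ moduli. For even $d$ it is the variety of $(\frac d2-1)$-planes in a smooth intersection of two quadrics in $\PP^{d+2}$ \cite{Casagrande}. For $d=2$ the estimate is explicit.

\begin{corollary}\label{cor3}
The anticanonical ring $R$ of any smooth quartic del Pezzo surface over an algebraically closed field of characteristic $p>7$ satisfies
\[
\frac16\Big(1-\frac7p\Big)^3\le s(R)\le\frac16 .
\]
\end{corollary}

The closest earlier results are the following. Upper bounds of the kind in Theorem \ref{thm2}, and their relation to $\alpha_F$, are due to Watanabe--Yoshida \cite{WY} and Pande \cite{Pande}, so what is new is the lower bounds. Caminata, Shideler, Tucker and Zerman \cite{CSTZ} obtained the limit $1/8$ for the Fermat cubic surface. The case $m=0$ of Theorem \ref{thm1} for generic points belongs to the work of Mehta--Ramadas \cite{MR} and Sun--Zhou \cite{SZ} on parabolic bundles. Remark \ref{rem-compare} compares the methods. We do not prove the existence of the limit for arbitrary del Pezzo surfaces of degree at most three. In those degrees we treat only very general surfaces in each characteristic.

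\bigskip

Let us explain the proof of Theorem \ref{thm1}. The trace of Frobenius is a bilinear form on $H^0(X,-\frac{p-1}2K_X)$, and the theorem would follow at once if this form were nondegenerate. For special configurations it is degenerate, so we enlarge the problem.

A configuration of $d+3$ points in $\PP^d$ corresponds to $d+3$ points on a line. The sections above are then $SL(2)$-invariant vectors in a tensor product which has a representation of weight $p-1$ at each of these points. We call these points \emph{heavy} and keep them fixed. We add $d+1$ or $d+2$ \emph{light} points of weight $1$, which we are free to move. The result is a space $V$ with a bilinear form. We prove that this form is nondegenerate for general light points, wherever the heavy points are (Theorem \ref{thm-nondeg}). Multiplication by two explicit determinants embeds $H^0(X,-\frac{p-3}2K_X)$ in $V$, and contracting the light factors produces the splitting.

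The space $V$ lies in a space $W_\ell$ on which the form is visibly perfect and on which Gaudin's commuting operators are self-adjoint. So it is enough to show that $V$ is a sum of generalized eigenspaces. An eigenvalue is a second order differential equation, and we sort the eigenvalues by the least degree of a polynomial solution. A Baxter operator shows that the eigenspaces for which this degree is maximal lie in $V$. It also shows that any other eigenvalue on $V$ forces a certain nonconstant polynomial to be a square. A dimension count excludes this for general light points.

Several ingredients come from the theory of the Gaudin model \cite{Gaudin}. For the description of its spectrum by differential equations with polynomial solutions see \cite{MTV}, and \cite{Varchenko} for characteristic $p$. Our Baxter operator is the Hecke operator of Etingof, Frenkel and Kazhdan \cite{EFK}, with integration over a local field replaced by the $(p-1)$-st derivative. A parallel between their theory and $p$-curvature was pointed out by Bezrukavnikov and Travkin \cite{BT}. The eigenvalues which we call admissible are modeled on Mochizuki's nilpotent admissible indigenous bundles \cite{Mochizuki}. All the properties of the Baxter operator that we need are proved below.

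\bigskip

The paper is arranged as follows. In \S\ref{sec2} we collect facts on $F$-signatures, on the varieties $X$ and on Gaudin operators. In \S\ref{sec3} we construct $V$ and the Baxter operator. Theorem \ref{thm1} is proved in \S\ref{sec4}, and Theorem \ref{thm2} and Corollary \ref{cor3} in \S\ref{sec5}. In \S\ref{sec6} we discuss del Pezzo surfaces of other degrees.

\section{Preliminaries}\label{sec2}

Throughout, $k$ is algebraically closed of odd characteristic $p$, and $q=p^\nu$.

\subsection{$F$-signature of anticanonical rings}\label{sec2.1}

We refer to \cite{BK,Pande,Tucker} for the standard facts in this subsection. Let $X$ be a smooth projective variety of dimension $d$ over $k$. Put $R_m=H^0(X,-mK_X)$ and $R=\bigoplus_{m\ge0}R_m$. The trace of the $\nu$-th Frobenius gives maps
\[
\Phi_\nu:R_{q-1+qj}\longrightarrow R_j ,
\]
which we extend by zero to the other degrees. They satisfy $\Phi_\nu(r^qs)=r\Phi_\nu(s)$ and $\Phi_\nu=\Phi_1\circ\Phi_{\nu-1}$.

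We say that $s\in R_m$ is \emph{$\nu$-split} if the map $\cO_X\to F^\nu_*\cO_X(-mK_X)$ which it defines splits. By duality this means that $\Phi_\nu(ss')\ne0$ for some $s'\in R_{q-1-m}$. Hence the sections which are not $\nu$-split form a subspace $I_{\nu,m}\subset R_m$, a factor of a $\nu$-split section is $\nu$-split, and
\begin{equation}\label{eq-sym}
\dim R_m/I_{\nu,m}=\dim R_{q-1-m}/I_{\nu,q-1-m}.
\end{equation}

Suppose that $X$ is isomorphic in codimension one to a normal projective variety $Z$ with $-K_Z$ ample and $\QQ$-Cartier. Then $R$ is a finitely generated normal domain, $\Phi_\nu$ generates $\mathrm{Hom}_R(F^\nu_*R,R)$ over $F^\nu_*R$, and $\dim R_m\sim\vol(-K_X)\,m^d/d!$. The $F$-signature of $R$ at its homogeneous maximal ideal and the Frobenius $\alpha$-invariant are given by
\[
s(R)=\lim_{\nu\to\infty}\frac1{q^{d+1}}\sum_{m=0}^{q-1}\dim R_m/I_{\nu,m},\qquad
\alpha_F(X)=\lim_{\nu\to\infty}\frac1q\min\{m: I_{\nu,m}\ne0\}.
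\]
The next lemma reduces both invariants to the first Frobenius. Its second half is the argument of \cite{Pande}.

\begin{lemma}\label{lem-first}
In this situation, let $r_0,\dots,r_d\in R$ be homogeneous elements which form a separating transcendence basis of the fraction field, and let $c=\sum\deg r_i$. Suppose that $p>2c+1$ and that $I_{1,m}=0$ for $m\le\frac{p-3}2$. Put $\kappa=1-\frac{2c+1}p$. Then $\frac\kappa2\le\alpha_F(X)\le\frac12$ and
\[
\kappa^{d+1}\frac{\vol(-K_X)}{2^d(d+1)!}\le s(R)\le\frac{\vol(-K_X)}{2^d(d+1)!}.
\]
\end{lemma}

\begin{proof}
We claim that every nonzero $s\in R_m$ with $m\le\kappa q/2$ is $\nu$-split. This is clear for $\nu=1$, so let $\nu\ge2$ and $q'=q/p$. The monomials in the $r_i$ with exponents less than $q'$ form a basis of the fraction field over its subfield of $q'$-th powers. Hence $s_1=\Phi_{\nu-1}(s\mu)\ne0$ for one such monomial $\mu$. Its degree is at most
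\[
\frac{m+(q'-1)(c-1)}{q'}\le\frac{p-2c-1}2+c-1=\frac{p-3}2 .
\]
So $\Phi_1(s_1s')$ is a nonzero constant for some $s'$. This constant equals $\Phi_\nu(s\mu s'^{q'})$, which proves the claim.

By the claim and \eqref{eq-sym},
\[
2\sum_{m\le\kappa q/2}\dim R_m\ \le\ \sum_m\dim R_m/I_{\nu,m}\ \le\ 2\sum_{m\le q/2}\dim R_m ,
\]
and the bounds on $s(R)$ follow. Finally \eqref{eq-sym} gives $I_{\nu,m}\ne0$ whenever $\dim R_m>\dim R_{q-1-m}$, so $\alpha_F(X)\le\frac12$.
\end{proof}

\subsection{Blow-ups at $d+3$ points}\label{sec2.2}

For a form $\phi$ in variables $u=(u_i)$ and a vector $v$, let $\deg_v\phi$ be the degree in $t$ of $\phi(u+tv)$. It is additive on products, and
\begin{equation}\label{eq-mult}
\deg_v\phi=\deg\phi-\mathrm{mult}_v\,\phi .
\end{equation}

Let $X$ be as in Theorem \ref{thm1}. We may take the centers to be the coordinate points and
\[
\one=(1,\dots,1),\qquad w=(w_1,\dots,w_{d+1}),
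\]
where the $w_i$ are distinct and nonzero. Since $-K_X=(d+1)H-(d-1)\sum E_i$, the space $R_m$ consists of the forms $\phi(u_1,\dots,u_{d+1})$ of degree $(d+1)m$ such that
\begin{equation}\label{eq-Rm}
\deg_{u_i}\phi\le2m\ \text{ for all }i,\qquad \deg_\one\phi\le2m,\qquad\deg_w\phi\le2m .
\end{equation}
The trace may be computed on $\PP^d$. Thus for $\phi\in R_{p-1}$ we have $\Phi_1(\phi)\ne0$ if and only if the monomial $(u_1\cdots u_{d+1})^{p-1}$ occurs in $\phi$ \cite[\S1.3]{BK}.

The following two results in characteristic zero are used only in \S\ref{sec5}.

\begin{theorem}\label{thm-char0}
Let $X$ be the blow-up of $\PP^d_\CC$ at $d+3$ points in linearly general position, $d\ge2$.
\begin{enumerate}
\item \cite{Bauer,Mukai,AM} $X$ is isomorphic in codimension one to a normal projective variety $Z$ with $-K_Z$ ample and $\QQ$-Cartier, namely the moduli space of rank two parabolic bundles on $\PP^1$ with $d+3$ points of weight $\frac12$.
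\item \emph{(Verlinde formula; see \cite[\S7]{SX}.)}
\[
h^0(X,-mK_X)=\frac1{2m+1}\sum_{j=0}^{2m}(-1)^{(d+1)j}\Big(\sin\frac{(2j+1)\pi}{4m+2}\Big)^{-(d+1)} .
\]
\end{enumerate}
\end{theorem}

\subsection{Gaudin operators}\label{sec2.3}

For $0\le a\le p-1$, the polynomials in $u$ of degree at most $a$ form the irreducible $SL(2)$-module of highest weight $a$. The Lie algebra acts by
\[
e=\partial_u,\qquad f=-u^2\partial_u+au,\qquad h=a-2\theta,\qquad\text{where }\theta=u\partial_u .
\]
The translations $\phi(u)\mapsto\phi(u+t)$ and the map $\iota\phi=u^a\phi(-1/u)$ are elements of the group, and $\iota f=-e\iota$. An invariant perfect pairing is given by
\[
\langle u^b,u^{a-b}\rangle=(-1)^b\binom ab^{-1},
\]
all other pairings of monomials being zero. For $a=p-1$ the right side is $1$, so in that case $\langle\phi,\psi\rangle$ is the coefficient of $u^{p-1}$ in $\phi\psi$.

Fix weights $a_0,\dots,a_n\le p-1$ and distinct points $w_0,\dots,w_n\in k$. Let $M$ be the space of polynomials in $u_0,\dots,u_n$ of degree at most $a_i$ in $u_i$, with the product pairing. A subscript $i$ denotes the action on the $i$-th variable. From now on $e=\sum e_i$, $f=\sum f_i$ and $\iota=\prod\iota_i$. Note that $e^p=0$. For $i\ne j$ put
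\[
\Omega_{ij}=e_if_j+f_ie_j+\tfrac12h_ih_j,
\]
\[
C_{ij}=\tfrac12a_ia_j-\Omega_{ij}=a_i\theta_j+a_j\theta_i-2\theta_i\theta_j-f_ie_j-f_je_i .
\]
The \emph{Gaudin operators} and their generating function are
\[
G_i=\sum_{j\ne i}\frac{C_{ij}}{w_i-w_j},\qquad
G(y)=\sum_i\frac{G_i}{y-w_i}=\sum_{i<j}\frac{C_{ij}}{(y-w_i)(y-w_j)} .
\]
The $G_i$ preserve the degree, are self-adjoint, and commute with each other and with the diagonal action of $SL(2)$ \cite{Gaudin}. These identities are integral away from $2$, so they hold over $k$.

At a point of weight one there is a well-known quadratic relation (cf.\ \cite{BaT}).

\begin{lemma}\label{lem-quad}
Suppose $a_j=1$ and put $c_i=(w_j-w_i)^{-1}$ for $i\ne j$. Then
\[
G_j^2-\Big(\sum_{i\ne j}c_ia_i\Big)G_j+\sum_{i\ne j}c_iG_i=0 .
\]
\end{lemma}

\begin{proof}
It suffices to check this in characteristic zero. The operator $C_{ji}$ is semisimple with eigenvalues $0$ and $a_i+1$, so $C_{ji}^2=(a_i+1)C_{ji}$. Traceless $2\times2$ matrices satisfy $xx'+x'x=\mathrm{tr}(xx')$. Hence $\Omega_{ji}\Omega_{ji'}+\Omega_{ji'}\Omega_{ji}=\Omega_{ii'}$ for distinct $i,i',j$, that is,
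\[
C_{ji}C_{ji'}+C_{ji'}C_{ji}=a_iC_{ji'}+a_{i'}C_{ji}-C_{ii'} .
\]
With all indices different from $j$ we obtain
\[
G_j^2-\Big(\sum c_ia_i\Big)G_j=\sum c_i^2C_{ji}-\sum_{i<i'}c_ic_{i'}C_{ii'}=-\sum c_iG_i .\qedhere
\]
\end{proof}

\section{Weighted points and the Baxter operator}\label{sec3}

Let $w_1,\dots,w_{d+1}$ be as in \S\ref{sec2.2} and put $w_0=0$. These are the \emph{heavy} points, of weight $a_i=p-1$. (The remaining heavy point of the introduction is at infinity and will not appear explicitly.) Let $N\ge0$ be even, let $n=d+1+N$, and choose further distinct \emph{light} points $w_{d+2},\dots,w_n$ of weight $a_i=1$. We now write $w$ for the vector of all the $w_i$ that belong to the variables in use. Put
\[
\ell=\frac{(d+1)(p-1)+N}2,\qquad T(y)=\prod_{i=0}^n(y-w_i)^{a_i},\qquad\alpha=\frac{T'}T .
\]
Thus $\deg T=2\ell+p-1$.

\begin{definition}\label{def-V}
Let $\overline M$ be the space of polynomials in $u_1,\dots,u_n$ of degree at most $a_i$ in $u_i$. Let $V\subset\overline M$ be the space of forms $\phi$ of degree $\ell$ with $\deg_\one\phi\le p-1$ and $\deg_w\phi\le p-1$.
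\end{definition}

For $N=0$ we have $V=R_{(p-1)/2}$. The product pairing on $\overline M$ is symmetric, and it pairs degree $j$ perfectly with degree $2\ell-j$.

To use the symmetry under $SL(2)$ we restore the variable $u_0$. Let $W\subset M$ be the kernel of $e$, and let $W_j$ be its part of degree $j$. For $\phi\in M$ write $\bar\phi=\phi|_{u_0=0}$. We call $\phi$ \emph{translation invariant} if $\phi(u+t\one)=\phi(u)$. In characteristic $p$ this is stronger than $e\phi=0$.

\begin{lemma}\label{lem-W}
\begin{enumerate}
\item For each heavy index $i$, setting $u_i=0$ is an isomorphism from $W$ onto the space of elements of $M$ not involving $u_i$. Its inverse is $\psi\mapsto-e^{p-1}(u_i^{p-1}\psi)$.
\item An element $\phi\in W_\ell$ is translation invariant if and only if $\deg_\one\bar\phi\le p-1$. In that case $\deg_w\phi=\deg_w\bar\phi$.
\item Put $\beta(\phi,\phi')=\langle\bar\phi,\bar\phi'\rangle$ for $\phi,\phi'\in W$. An operator on $M$ which commutes with $e$ and is self-adjoint (resp.\ skew-adjoint) is also self-adjoint (resp.\ skew-adjoint) for $\beta$.
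\end{enumerate}
\end{lemma}

\begin{proof}
(1) The proposed inverse lands in $W$ because $e^p=0$, and it restricts to $\psi$ because $(p-1)!=-1$. If $\phi\ne0$ vanishes at $u_i=0$, its order in $u_i$ lies between $1$ and $p-1$, so $e\phi\ne0$.

(2) If $\phi$ is translation invariant, then $\phi=\bar\phi(u_1-u_0,\dots,u_n-u_0)$. Hence $\deg_\one\bar\phi=\deg_{u_0}\phi\le p-1$, and $\deg_w\phi=\deg_w\bar\phi$ because $w_0=0$. Conversely, if $\deg_\one\bar\phi\le p-1$, the same expression defines an element of $W$, which equals $\phi$ by (1).

(3) By (1), $W=e^{p-1}M$. Since $e^{p-1}$ is self-adjoint, $\langle\psi,\phi'\rangle$ depends only on $e^{p-1}\psi$ when $\phi'\in W$. As $\beta(\phi,\phi')=\langle u_0^{p-1}\bar\phi,\phi'\rangle$, we get
\[
\beta(-e^{p-1}\psi,\phi')=\langle\psi,\phi'\rangle\qquad\text{for all }\psi\in M,\ \phi'\in W .
\]
The assertion follows from this formula.
\end{proof}

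We thus identify $V$ with the space of translation invariant $\phi\in W_\ell$ such that $\deg_w\phi\le p-1$. The form $\beta$ is perfect on $W_\ell$, and the $G_i$ are self-adjoint for it.

\begin{definition}
Let $S(y)\phi=\phi\big((y-w_0)u_0,\dots,(y-w_n)u_n\big)$. The \emph{Baxter operator} is
\[
Q(y)=-e^{p-1}\iota\,S(y):W\longrightarrow W .
\]
\end{definition}

Explicitly, $Q(y)\phi=-e^{p-1}\tilde\phi$, where
\begin{equation}\label{eq-tilde}
\tilde\phi(u)=\prod_iu_i^{a_i}\cdot\phi\Big(\frac{w_0-y}{u_0},\dots,\frac{w_n-y}{u_n}\Big).
\end{equation}
So $Q(y)$ maps $W_j$ to $W_{2\ell-j}$, and on $W_j$ it is a polynomial in $y$ of degree at most $j$.

\begin{proposition}\label{prop-Q}
\begin{enumerate}
\item $Q''-\alpha Q'+Q\,G(y)=0$, where primes denote derivatives in $y$.
\item $Q(y)$ commutes with every $G_i$ on $W$.
\item For a heavy index $i$ and $\phi\in W$, put $\psi=\phi|_{u_i=0}$. Then
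\[
\big(Q(w_i)\phi\big)\big|_{u_i=0}=\prod_{j\ne i}u_j^{a_j}\cdot\psi\Big(\Big(\frac{w_j-w_i}{u_j}\Big)_{j\ne i}\Big).
\]
In particular $Q(w_i)^2$ is the nonzero scalar $T_i=\prod_{j\ne i}(w_i-w_j)^{a_j}$.
\item $Q(y)$ preserves $V$, and $Q(y)|_V=y^\ell\,\mathrm{id}+(\text{terms of lower degree in }y)$.
\item The $G_i$ preserve $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\{e,f,\theta\}$ put $x(y)=\sum x_i/(y-w_i)$. We have
\begin{equation}\label{eq-S}
S'=S\,\theta(y),\qquad Sf_i=(y-w_i)f_iS,\qquad e_iS=(y-w_i)Se_i ,
\end{equation}
and also $e^{p-1}\iota f=-e^p\iota=0$.

(1) By definition
\[
G(y)=\sum_{i\ne j}\frac{a_i\theta_j-\theta_i\theta_j-f_ie_j}{(y-w_i)(y-w_j)} .
\]
For $i=j$ the numerator equals $-\theta_i$. Hence
\[
G(y)=\alpha\,\theta(y)-\theta(y)^2-\theta'(y)-f(y)e(y).
\]
By \eqref{eq-S} this gives $S''-\alpha S'+SG(y)=-Sf(y)e(y)=-fS\,e(y)$. Now apply $e^{p-1}\iota$.

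(2) By \eqref{eq-S}, $[S,f_ie_j]=(w_j-w_i)f_iSe_j$, and $S$ commutes with the $\theta_i$. So
\[
[S,G_i]=\sum_{j\ne i}(f_iSe_j-f_jSe_i)=f_iSe-fSe_i .
\]
The first term vanishes on $W$ and the second is killed by $e^{p-1}\iota$. Since $G_i$ commutes with $e^{p-1}\iota$, we get (2).

(3) For $y=w_i$, the polynomial \eqref{eq-tilde} is $u_i^{p-1}$ times the right side of the asserted formula, so the formula follows from Lemma \ref{lem-W}(1). Applying it twice multiplies $\psi$ by $\prod_{j\ne i}(w_j-w_i)^{a_j}$. This is $T_i$, because $\sum_{j\ne i}a_j=2\ell$ is even.

(4) Let $\phi\in V$. We may assume that $y$ differs from all the $w_i$. By \eqref{eq-mult} and translation invariance, $\phi$ has multiplicity $\ell$ at $\one$ and at least $\ell-p+1$ at $v=w-y\one$. The substitution in \eqref{eq-tilde} is an automorphism of the torus which exchanges $\one$ and $v$. Since $\tilde\phi$ has degree $\ell+p-1$, we find
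\[
\deg_\one\tilde\phi\le2p-2,\qquad\deg_v\tilde\phi\le p-1 .
\]
The operator $\partial_t^{p-1}$ kills $t^j$ unless $j\equiv-1\pmod p$. Hence
\[
(e^{p-1}\tilde\phi)(u+t\one)=\partial_t^{p-1}\big(\tilde\phi(u+t\one)\big)
\]
does not depend on $t$, and $Q(y)\phi$ is translation invariant. Consequently $\deg_wQ(y)\phi=\deg_vQ(y)\phi\le p-1$, so $Q(y)\phi\in V$.

The coefficient of $y^\ell$ in $Q(y)\phi$ is $-e^{p-1}\iota\phi$. Now $\phi$ is fixed by the translations and has weight $\deg T-2\ell=p-1$. The Weyl module of this weight is the irreducible module of \S\ref{sec2.3} with $a=p-1$. By its universal property \cite[II.2.13]{Jantzen}, there is a homomorphism from it to $M$ with $1\mapsto\phi$. In that module $-e^{p-1}\iota\,1=-\partial_u^{p-1}u^{p-1}=1$. Hence $-e^{p-1}\iota\phi=\phi$.

(5) By (3), $Q(y)$ is invertible on $W_\ell$ for general $y$. So $G(y)=Q^{-1}(\alpha Q'-Q'')$ preserves $V$ by (4), and so do its residues.
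\end{proof}

\section{Splitting along anticanonical divisors}\label{sec4}

In this section $N$ is the even one of the numbers $d+1$, $d+2$. Theorem \ref{thm1} will be deduced from the following.

\begin{theorem}\label{thm-nondeg}
For arbitrary heavy points and general light points, the pairing on $V$ is nondegenerate.
\end{theorem}

For $\sigma=(\sigma_0,\dots,\sigma_n)\in k^{n+1}$, let $W_j^\sigma\subset W_j$ be the joint generalized eigenspace of the $G_i$ with eigenvalues $\sigma_i$, and put
\[
L_\sigma=\partial_y^2-\alpha\,\partial_y+\sum_i\frac{\sigma_i}{y-w_i}.
\]
If $\phi\in W$ is a joint eigenvector with eigenvalue $\sigma$, then every coordinate of $Q(y)\phi$ is a polynomial solution of $L_\sigma$, by Proposition \ref{prop-Q}(1). We call $\sigma$ \emph{admissible} if $L_\sigma$ has no nonzero polynomial solution of degree less than $\ell$.

The proof of Theorem \ref{thm-nondeg} takes five steps. The light points are arbitrary in the first three.

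\bigskip
\noindent\underline{Step 1:} If $\sigma$ is admissible, then $W_\ell^\sigma\subset V$.

\bigskip
First, $W_j^\sigma=0$ for $j<\ell$. Otherwise it contains an eigenvector $\psi$. Then $Q(y)\psi$ is nonzero because $Q(0)$ is invertible, and its coordinates are solutions of degree at most $j$.

Let $\phi\in W_\ell^\sigma$. Translations commute with $e$ and with the $G_i$, so the coefficient of $t^j$ in $\phi(u+t\one)$ lies in $W^\sigma_{\ell-j}$. Hence $\phi$ is translation invariant. By Lemma \ref{lem-W}(2) and \eqref{eq-mult}, $\bar\phi$ has multiplicity at least $\ell-p+1$ at $\one$.

The same holds for $Q(0)\phi$, which lies in $W_\ell^\sigma$ by Proposition \ref{prop-Q}(2). By Proposition \ref{prop-Q}(3), the multiplicity of $\overline{Q(0)\phi}$ at $\one$ is that of $\bar\phi$ at $w$. Therefore $\phi\in V$.

\bigskip
\noindent\underline{Step 2:} Let $\sigma$ be a joint eigenvalue on $W$. The polynomial solutions of $L_\sigma$ form a free $k[y^p]$-module of rank one. Its monic generator $P$ does not vanish at the heavy points. The roots of $P$ are double at light points and simple elsewhere, and all residues of $T/P^2$ at these roots vanish.

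\bigskip
There is a nonzero polynomial solution, as in Step 1. Let $c\in k$ and let $a$ be its weight, with $a=0$ if $c$ is not one of the $w_i$. The order $\mu$ at $c$ of a nonzero solution satisfies the indicial equation
\begin{equation}\label{eq-ind}
\mu(\mu-1-a)\equiv0\pmod p .
\end{equation}
In particular $p\mid\mu$ at a heavy point.

Let $P_1,P_2$ be nonzero solutions. Then $(P_1P_2'-P_1'P_2)/T$ has derivative zero, so
\[
(P_2/P_1)'=\epsilon(y^p)\,T/P_1^2
\]
for a rational function $\epsilon$. If $\epsilon\ne0$, the order of the right side at $y=0$ is congruent to $-1$ modulo $p$, which is impossible for a derivative. So $P_2/P_1\in k(y^p)$, and the module of solutions is free of rank one. Its generator $P$ has no root of multiplicity $\ge p$. Hence by \eqref{eq-ind} a root $c$ of $P$ has weight $a\in\{0,1\}$ and multiplicity $a+1$.

To compute the residue at $c$, put $x=y-c$. Let $P_1=1$ if $a=0$, and let $P_1=1+\sigma_jx$ if $c=w_j$ is light. Then $L_\sigma P_1=O(x^a)$. Indeed, in the light case the polar term cancels, and the constant term vanishes by Lemma \ref{lem-quad}. For $\omega=P_1P'-P_1'P$ we get
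\[
(\omega/T)'=-P\,(L_\sigma P_1)/T=O(x^{a+1}).
\]
Since $a+1<p$, it follows that $\omega/T=c_0+O(x^{a+2})$, and $c_0\ne0$ because $P'$ has order $a$. Thus
\[
(P_1/P)'=-\omega/P^2=-c_0\,T/P^2+O(1),
\]
and $T/P^2$ has no residue at $c$.

\bigskip
\noindent\underline{Step 3:} If $\sigma$ is a joint eigenvalue on $V$, then $\deg P=\ell-pr$ for some $r\ge0$, and there is a monic polynomial $\eta$ of degree $r$ such that
\begin{equation}\label{eq-square}
\partial_y^{p-1}\big(T/P^2\big)=-\eta(y^p)^2 .
\end{equation}

\bigskip
Let $V_\sigma\subset V$ be the space of joint eigenvectors with eigenvalue $\sigma$. By Proposition \ref{prop-Q} and Step 2, it is preserved by $Q(y)$, and
\[
Q(y)|_{V_\sigma}=P(y)\,H(y^p)
\]
for a monic polynomial $H$ with coefficients in $\mathrm{End}(V_\sigma)$. Let $r=\deg H$. Then $\deg P=\ell-pr$. From $2pr\le2\ell\le(d+1)p+1$ we get
\begin{equation}\label{eq-r}
2r\le d+1 .
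\end{equation}

By Step 2, the polar parts of $T/P^2$ involve only the exponents $-2$ and $-3$, and these terms are killed by $\partial_y^{p-1}$. At infinity the leading term of $T/P^2$ is $y^{2pr+p-1}$. Hence
\[
\partial_y^{p-1}(T/P^2)=-g(y^p)
\]
for a monic polynomial $g$ of degree $2r$. At a heavy point $w_i$ the function $T/P^2$ has order $p-1$, so $g(w_i^p)=T_i/P(w_i)^2$. By Proposition \ref{prop-Q}(3), this scalar equals $H(w_i^p)^2$.

So $H^2-g\cdot\mathrm{id}$ has degree less than $2r$ and vanishes at $d+2$ distinct points. It is zero by \eqref{eq-r}. Since $H$ is monic and $p\ne2$, comparing coefficients in $H^2=g\cdot\mathrm{id}$ from the top down shows that every coefficient of $H$ is a scalar. Thus $H=\eta\cdot\mathrm{id}$ and $g=\eta^2$.

\bigskip
\noindent\underline{Step 4:} For general light points, every joint eigenvalue on $V$ is admissible.

\bigskip
We must exclude $r\ge1$ in Step 3. Let $\Pi=\prod_{i=0}^{d+1}(y-w_i)$. By \eqref{eq-square}, the function $T/P^2-y^{p-1}\eta(y^p)^2$ is killed by $\partial_y^{p-1}$, so its partial fraction expansion can be integrated term by term. By Step 2, the result has the form $B/P$, where $B$ is a polynomial prime to $P$. Its degree satisfies $\deg B\le\deg P+2pr+p-1=\ell+pr+p-1$. Therefore
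\begin{equation}\label{eq-T}
T=B'P-BP'+y^{p-1}\eta(y^p)^2P^2 .
\end{equation}

Now forget the light points. Let $Y_r$ be the locally closed set of all triples of polynomials $(\eta,P,B)$ such that
\begin{enumerate}
\item[i.] $\eta$ and $P$ are monic of degrees $r$ and $\ell-pr$, and $\deg B\le\ell+pr+p-1$;
\item[ii.] $P$ is prime to $B\Pi$;
\item[iii.] the right side of \eqref{eq-T} is divisible by $\Pi^{p-1}$.
\end{enumerate}
Consider the morphism
\[
Y_r\longrightarrow\mathbb A^r\times\mathbb A^{d+2},\qquad
(\eta,P,B)\mapsto\Big(\eta,\ \frac BP(w_0),\dots,\frac BP(w_{d+1})\Big).
\]
Fix a triple $(\eta,P_0,B_0)$ and let $(\eta,P,B)$ lie in the same fiber. At each heavy point, the function $B/P-B_0/P_0$ vanishes, and its derivative vanishes to order at least $p-1$. So the function vanishes there to order at least $p$. Hence
\[
(BP_0-B_0P)/\Pi^p
\]
is a polynomial of degree at most $2\ell+p-1-p(d+2)=N-d-2$.

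This polynomial determines $(P,B)$. Indeed, the difference $(\delta P,\delta B)$ of two pairs giving the same polynomial satisfies $P_0\,\delta B=B_0\,\delta P$. Then $P_0$ divides $\delta P$, which has smaller degree, so $\delta P=\delta B=0$. It follows that the fibers have dimension at most $N-d-1$, and
\[
\dim Y_r\le N+r+1 .
\]

The polynomials $b$ of degree at most $2r$ act freely on $Y_r$ by $B\mapsto B+b(y^p)P$, without changing the right side of \eqref{eq-T}. So the polynomials $T$ which arise from $Y_r$ form a constructible set of dimension at most
\[
(N+r+1)-(2r+1)=N-r .
\]
On the other hand, $T=\Pi^{p-1}\prod_{j=d+2}^n(y-w_j)$ moves in an irreducible family of dimension $N$ as the light points vary. Only finitely many values of $r$ are possible. Hence $r=0$ for general light points.

\bigskip
\noindent\underline{Step 5:} End of the proof of Theorem \ref{thm-nondeg}.

\bigskip
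By Proposition \ref{prop-Q}(5), $V$ is the sum of its intersections with the spaces $W_\ell^\sigma$. By Steps 1 and 4,
\[
V=\bigoplus_{\sigma\ \text{admissible}}W_\ell^\sigma .
\]
The $G_i$ are self-adjoint for the perfect form $\beta$ on $W_\ell$. So distinct generalized eigenspaces are orthogonal, and $\beta$ is nondegenerate on each of them. This proves Theorem \ref{thm-nondeg}.

\bigskip

It remains to remove the light points. For this we use determinants of the kind introduced by Castravet and Tevelev \cite{CT}.

\begin{lemma}\label{lem-gamma}
For any even $N\ge0$, there is a nonzero form $\gamma(u_1,\dots,u_n)$ of degree $d+1+N/2$ such that $\deg_\one\gamma\le2$, $\deg_w\gamma\le2$, and $\gamma$ has degree at most $2$ in each heavy variable and at most $1$ in each light variable. In particular $R_1\ne0$.
\end{lemma}

\begin{proof}
Let $J$ be an interval of integers, let $b\ge 0$, and put $l=|J|+b\le n$. Let $\Delta(J,b)$ be the $l\times l$ determinant whose columns are $(w_i^j)_{1\le i\le l}$ for $j\in J$ and $(u_iw_i^j)_{1\le i\le l}$ for $0\le j<b$. It is a multilinear form of degree $b$ in $u_1,\dots,u_l$. It is nonzero, because each coefficient is, up to sign and a monomial in the $w_i$, a product of two Vandermonde determinants. Column operations show that
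\[
\deg_\one\Delta(J,b)\le\big|[0,b-1]\setminus J\big|,\qquad
\deg_w\Delta(J,b)\le\big|[1,b]\setminus J\big| .
\]
Let $b=\lfloor\frac{d+1}2\rfloor$ and $b'=\lceil\frac n2\rceil$. Then
\[
\gamma=\Delta([0,d-b],b)\cdot\Delta([1,n-b'],b')
\]
has the required properties. For $N=0$ it lies in $R_1$ by \eqref{eq-Rm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
After multiplying $s$ by a power of a nonzero element of $R_1$, we may assume that $m=\frac{p-3}2$. Choose light points as in Theorem \ref{thm-nondeg} and $\gamma$ as in Lemma \ref{lem-gamma}. By \eqref{eq-Rm}, $s\gamma$ is a nonzero element of $V\subset\overline M$. So $\langle s\gamma,\phi\rangle\ne0$ for some $\phi\in V$.

Pair $\gamma$ with $\phi$ in the light variables only, treating $u_1,\dots,u_{d+1}$ as scalars, and call the result $s'$. It is a form in $u_1,\dots,u_{d+1}$ of degree
\[
(d+1+N/2)+\ell-N=(d+1)\frac{p+1}2 ,
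\]
and it has degree at most $p+1$ in each variable. The pairing is invariant under a separate translation of each light variable. So for $v=\one$ and $v=w$, the polynomial $s'(u+tv)$ is obtained by pairing $\gamma(u+tv)$ with $\phi(u+tv)$, which gives $\deg_vs'\le2+(p-1)$. Thus $s'\in R_{(p+1)/2}$.

By \S\ref{sec2.3}, the coefficient of $(u_1\cdots u_{d+1})^{p-1}$ in $ss'$ is $\langle s\gamma,\phi\rangle\ne0$. Hence $\Phi_1(ss')\ne0$, and $s$ is $1$-split.
\end{proof}

\section{Limit $F$-signatures}\label{sec5}

We first compute the volume.

\begin{lemma}\label{lem-vol}
For $X$ as in Theorem \ref{thm2}, $\vol(-K_X)=2^dA_d$.
\end{lemma}

\begin{proof}
In Theorem \ref{thm-char0}(2) the terms with indices $j$ and $2m-j$ are equal. By dominated convergence,
\[
\lim_{m\to\infty}\frac{h^0(X,-mK_X)}{m^d}=\Big(\frac4\pi\Big)^{d+1}\sum_{j\ge0}\frac{(-1)^{(d+1)j}}{(2j+1)^{d+1}} .
\]
By Euler's formula (see \cite{Stanley}), the sum on the right is $\frac12(\frac\pi2)^{d+1}A_d/d!$.
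\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $Z$ be as in Theorem \ref{thm-char0}(1), and let $U$ be a common open subset of $X$ and $Z$ whose complements have codimension at least two. The $\mathbb G_m$-bundle of $K_U$ is an open subset of the normal variety $\mathrm{Spec}\,R$, with complement of codimension at least two. Choose homogeneous $r_0,\dots,r_d\in R$ such that $dr_0\wedge\dots\wedge dr_d$ is generically nonzero.

Spread out these data over a finitely generated ring $\Lambda\subset\CC$. After inverting one element of $\Lambda$, we may assume that all the properties just listed hold in every geometric fiber, that the centers stay in linearly general position, and that the graded pieces of $R_\Lambda$ are locally free. We may also assume that all primes up to $2\sum\deg r_i+1$ are invertible.

By normality, $R_t$ is the ring of functions on the $\mathbb G_m$-bundle over $U_t$, so it is the anticanonical ring of $X_t$. It has the same Hilbert function as $R$. By Theorem \ref{thm1}, Lemma \ref{lem-first} applies to $X_t$, with $c$ independent of $t$. The theorem now follows from Lemma \ref{lem-vol}.
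\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
A smooth quartic del Pezzo surface is the blow-up of $\PP^2$ at five points, no three of them collinear. Its anticanonical ring is generated by $R_1$, so $R_1$ contains a separating transcendence basis. Apply Theorem \ref{thm1} and Lemma \ref{lem-first} with $c=3$ and $\vol(-K_X)=4$.
\end{proof}

\begin{remark}\label{rem-special}
Let $p=3$, and let $X\subset\PP^4$ be cut out by $q_1=\sum_{i=0}^4x_i^2$ and $q_2=\sum_{i=0}^4\lambda_ix_i^2$, where $\lambda_0=0$ and $\lambda_1,\dots,\lambda_4$ are the fourth roots of unity. By Fedder's description of the trace \cite{Fedder}, $\Phi_1(x_0x_j)\ne0$ if and only if $\prod x_i^2$ occurs in $x_0x_j(q_1q_2)^2$. For $j\ne0$ it does not occur, by parity. For $j=0$ its coefficient is $4\sum_{1\le i<i'\le4}\lambda_i\lambda_{i'}=0$. So $x_0\in R_{(p-1)/2}$ is not $1$-split.

It follows that no multiple of $x_0^{q/3}$ is $\nu$-split. Hence $\alpha_F(X)\le\frac13$ and $s(R)<\frac16$, whereas a very general quartic del Pezzo surface has $s(R)=\frac16$ by Proposition \ref{prop-general} below.
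\end{remark}

\begin{remark}\label{rem-compare}
We briefly compare our argument with the earlier ones.

The computations for diagonal hypersurfaces in \cite{GM,CSTZ} rest on the representation ring of Han and Monsky, that is, on the Jordan decomposition of tensor products of modules over $k[x]$. This requires a single equation which is a sum of terms in separate variables. It is there that Gessel and Monsky found the numbers $A_d$, in the limit Hilbert--Kunz multiplicities of quadrics. For two diagonal quadrics one would need modules over a polynomial ring in two variables, for which there is no such classification. In Theorem \ref{thm2} the numbers $A_d$ come instead from the Verlinde formula.

The splitting theorems of \cite{MR,SZ} concern generic pointed curves and are obtained by degeneration. Semicontinuity, which we also use in \S\ref{sec6}, gives a dense open set of configurations for each $p$. This open set depends on $p$, so it says nothing about the reductions of a fixed surface defined over a number field. In Theorem \ref{thm-nondeg} only the light points have to be general, and they may be chosen anew for each prime.
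\end{remark}

\section{Del Pezzo surfaces of other degrees}\label{sec6}

Del Pezzo surfaces of degree at least six are toric, so their $F$-signatures do not depend on $p$ \cite{VK}. Frobenius summands on the quintic surface have been studied by Hara \cite{Hara}. For completeness we give a short argument for this surface based on \S\ref{sec3}. Together with Corollary \ref{cor3}, it shows that the limit $F$-signature exists for every smooth del Pezzo surface of degree at least four.

\begin{proposition}
The anticanonical ring of the smooth quintic del Pezzo surface has limit $F$-signature $\frac5{24}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-first} with $c=3$, it is enough to show that the trace form on $R_{(p-1)/2}$ is nondegenerate. Take $d=2$ and $N=0$ in \S\ref{sec3}, so that $\ell=\frac{3(p-1)}2<2p$. By Lemma \ref{lem-W}, which does not depend on the points $w_i$ except for its assertion on $\deg_w$, this form is the restriction of $\beta$ to the space $V_1$ of translation invariant elements of $W_\ell$.

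Write $\phi(u+t\one)=\sum t^je^{(j)}\phi$. For $\phi\in W$ only multiples of $p$ occur as exponents, so $V_1$ is the kernel of $e^{(p)}$ on $W_\ell$. Since $e^{(p)}$ is skew-adjoint for $\beta$, we have $V_1^\perp=e^{(p)}W_{\ell+p}$. So we must show that $(e^{(p)})^2$ is injective on $W_{\ell+p}$.

The space $W_{\ell-p}\oplus W_\ell\oplus W_{\ell+p}$ consists of the vectors in $M$ which are killed by $e$ and on which $h$ acts by $-1$. Hence it is the space of $\mathfrak{sl}_2$-homomorphisms from the irreducible module of weight $p-1$ to $M$. As such it is the Frobenius twist of an $SL(2)$-module with weights $2,0,-2$, and $e^{(p)}$ is the raising operator of that module \cite[II.10.5]{Jantzen}. The composition factors are trivial or adjoint. Since $p\ne2$, the square of the raising operator is injective on the weight space $-2$.
\end{proof}

In lower degrees we have only the following generic statement.

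\begin{proposition}\label{prop-general}
Let $k$ be uncountable, and let $X$ be a very general del Pezzo surface of degree $\delta\le4$ over $k$. If $\delta\le2$, assume $p\ge5$. Then $\alpha_F(X)=\frac12$ and $s(R)=\frac\delta{24}$.
\end{proposition}

\begin{proof}
As in the proof of Lemma \ref{lem-first}, it suffices to show that the trace form on $R_{(q-1)/2}$ is nondegenerate for every $q$.

Let $S$ be $\PP^1\times\PP^1$ or the toric del Pezzo surface of degree six. Then $H^0(S,-\frac{q-1}2K_S)$ has a basis indexed by the lattice points of a centrally symmetric polygon. The trace form pairs opposite points, so it is nondegenerate.

Let $\Gamma$ be a group of rotations of the polygon, of order $2$ in the first case and of order $2$, $3$ or $6$ in the second. It acts on $S$ freely in codimension one. Its fixed points lie in the torus, where it preserves the invariant two-form. So $S/\Gamma$ is a del Pezzo surface with Du Val singularities, of degree $4$, $3$, $2$ or $1$ respectively, and its anticanonical ring is the ring of invariants. Since $p\nmid|\Gamma|$, the trace form stays nondegenerate on the invariants.

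For each $\delta\le4$, the Du Val del Pezzo surfaces of degree $\delta$ belong to a single irreducible family of weighted complete intersections \cite{HW}. By \cite{Fedder}, the trace form is described by coefficients of a power of the equations, so its nondegeneracy is an open condition for each $q$. We have just seen that these countably many open sets are nonempty.
\end{proof}

\end{document}
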